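# The auxiliary field problem: a signature obstruction and a pure spinor criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for a free supersymmetric theory to have an off-shell formulation with finitely many auxiliary fields. For minimal supersymmetry in six and ten dimensions, a covariant formulation exists exactly when one vector bundle on the projective nilpotence variety has a real equivariant Lagrangian subbundle. A signature argument, which assumes no covariance, excludes finite formulations of non-abelian maximally supersymmetric Yang–Mills theory and of maximal supergravity. Without dimensionful constants, exactly 17 of the 32 supersymmetries of linearized eleven-dimensional supergravity can be taken off shell. By contrast, $m$ free $\mathcal N=4$ vector multiplets can be taken fully off shell if and only if $8\mid m$, and Lorentz covariantly if and only if $64\mid m$.

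## 1. Introduction

We work in Minkowski space of dimension $d\ge3$, with $N$ real supercharges. An *off-shell formulation* is a local action with finitely many fields on which supersymmetry closes on translations and gauge transformations, without field equations or central charges. It is *homogeneous* if it contains no dimensionful constants and the weight $w=d-2(\text{mass dimension})$ is even for bosons and odd for fermions. The usual massless actions are homogeneous.

### Previous results

- Siegel and Roček [2] excluded finite auxiliary fields for $\mathcal N=4$ Yang–Mills theory by counting fermions. The count assumes that the fields form Lorentz and $SU(4)$ multiplets; see [4, §2]. Rivelles and Taylor [3] extended such counting to higher dimensions and supergravity.
- Berkovits closed nine supersymmetries of ten-dimensional Yang–Mills theory. Nine is maximal within his ansatz of seven auxiliary fields [5, 6].
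- Linearized eleven-dimensional supergravity has been formulated with four off-shell supersymmetries [7]. A multiplet with 17 is known after reduction to two dimensions [8, §6].
- The hypermultiplet with its usual symmetries has no finite formulation [9]. The relaxed hypermultiplet [10] and linearized ten-dimensional $\mathcal N=1$ supergravity [11] do have one.

The pure spinor formalism describes multiplets by sheaves on the variety of square-zero supercharges [12]. Hahner, Noja, Saberi and Walcher [1] studied duality and extensions of these sheaves in six dimensions, where the projective variety is $Y=\mathbb P^1\times\mathbb P^3$. It has not been known how to tell from the sheaf whether a finite off-shell formulation exists; compare [13, §1].

### New results

Put $\rho_1,\dots,\rho_8=1,2,4,4,8,8,8,8$ and $\rho_{k+8}=16\rho_k$.

**Theorem A.** Suppose a local quadratic action with finitely many fields propagates $n$ massless bosonic polarizations, in the sense of (3) below. If $k>N/2$ supercharges close off shell, then $2^{\lceil k/2\rceil-1}$ divides $2n$. If the formulation is homogeneous, then $\rho_k$ divides $2n$.

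No Lorentz or R-symmetry covariance is assumed, and the number of derivatives is arbitrary.

The next theorems concern homogeneous free theories in the Batalin–Vilkovisky (BV) formalism, covariant under a reductive group $G$, which may be trivial. We call such a theory *solvable* if finitely many auxiliary fields take it off shell $G$-covariantly. Each theory $C$ has pure spinor sheaves $\mathcal H^t(C)$ on $Y$ and a class $[C]$ in a cobordism group. These are defined in §§3–4.

**Theorem B.**

(a) $C$ is solvable if and only if $[C]=0$, and if and only if $C$ is cobordant to a theory whose sheaves on $Y$ all vanish.

(b) Suppose $Y$ is smooth of odd codimension $c$ and $G_{\mathbb C}$ acts transitively on it. Then $C$ is solvable if and only if $\mathcal H^{(c+1)/2}(C)$ has an equivariant Lagrangian subbundle defined over $\mathbb R$.

**Theorem C.** Every Lorentz-covariant free theory with the usual relation between spin and statistics has a formulation in which $N/2+1$ supercharges close off shell. For linearized eleven-dimensional supergravity, the maximum over homogeneous formulations is exactly 17.

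**Theorem D.** Consider $m\ge1$ free maximally supersymmetric vector multiplets.

(a) For $3\le d\le10$, an off-shell formulation with all 16 supercharges exists if and only if $8\mid m$.

(b) For $d=4$, a homogeneous Lorentz-covariant one exists if and only if $64\mid m$.

(c) None is Lorentz covariant in $d=10$. In $d=4$, none is covariant under both the Lorentz group and the usual $SU(4)$.

**Theorem E.** Let $G_f$ be compact. Consider six-dimensional hypermultiplets with scalars in $\mathbf 2\otimes F$, where $F=\bigoplus_jV_j\otimes F_j$ is a quaternionic representation of $SU(2)_R\times G_f$ and $V_j$ has isospin $j$. An off-shell formulation covariant under $\mathrm{Spin}(5,1)\times SU(2)_R\times G_f$ exists if and only if
$$F_0\oplus F_2\oplus F_4\oplus\cdots\;\cong\;F_1\oplus F_3\oplus F_5\oplus\cdots .$$

The known negative and positive cases [9, 10] are $F=F_0$ and $F=\mathbf 2$.

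The negative results also apply to interacting theories (§2). The existence results are for free theories only, and we do not minimize the number of auxiliary fields.

The use of Clifford module dimensions goes back to [2]. We also adapt matrix factorizations [14], algebraic surgery [15] and grade restriction windows [16]. The forms we need are proved below.

## 2. The signature obstruction

Let $V$ be Minkowski space, with signature $(-+\cdots+)$, and let $\Sigma$ be the real space of supercharges. The bracket defines
$$W(p,\lambda)=p_\mu\Gamma^\mu_{\alpha\beta}\lambda^\alpha\lambda^\beta .$$
The boost in the $(e_0,e_1)$-plane splits $\Sigma=\Sigma_+\oplus\Sigma_-$ into halves. Along the path $p(s)=(e_0+e_1)+s(e_0-e_1)$,
$$W(p(s),\lambda)=|\lambda_+|^2+s|\lambda_-|^2, \tag{1}$$
with positive definite norms. The momentum $p(1)$ is timelike and $p(-1)$ is spacelike.

Let $K_B(\partial)$ and $K_F(\partial)$ be the bosonic and fermionic kinetic operators. Write the supersymmetries as $\delta\phi=A_1\psi$, $\delta\psi=A_2\phi$, where $A_i(\partial,\lambda)$ is linear in $\lambda\in\Sigma'\subset\Sigma$. Invariance of the action says $K_BA_1+A_2^*K_F=0$. For real $p$ put
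$$K=\begin{pmatrix}K_B(ip)&0\\0&iK_F(ip)\end{pmatrix},\qquad Q(\lambda)=\begin{pmatrix}0&A_1(ip,\lambda)\\-iA_2(ip,\lambda)&0\end{pmatrix}.$$
The matrix $K$ annihilates gauge transformations, so off-shell closure gives
$$K^*=K,\qquad KQ=Q^*K,\qquad K(Q^2-W)=0. \tag{2}$$
In the homogeneous case, conjugation by $\operatorname{diag}(i^{\lceil w/2\rceil})$ makes $K$ and $Q$ real.

Let $\mathcal F_s$ be the space of field components modulo $\ker K(p(s))$. It has a nondegenerate Hermitian form. By (2), each $Q(\lambda)$ acts on it and multiplies the form by $W(p(s),\lambda)$.

Fix a compact group of symmetries that fixes the path. Let $\sigma_s$ be the equivariant signature of $\mathcal F_s$, that is, the character of its positive part minus that of its negative part. We say that the action *propagates* the space of polarizations $\Pi$ if
$$\sigma_1-\sigma_{-1}=2\operatorname{ch}\Pi \tag{3}$$
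holds for bosons and for fermions separately.

Condition (3) holds whenever a continuous equivariant change of basis brings $K(p(s))$ to the form $s\,1_\Pi\oplus K'(s)\oplus0$ with $K'$ invertible. This is the usual simple pole with positive residue. Condition (3) is unchanged by invertible field redefinitions and by adding fields with a constant kinetic matrix.

For the standard actions it can be checked directly. For $s\ne0$, write $p^\perp=V_\perp\oplus\mathbb R\nu$ with $\nu^2=\operatorname{sgn}s$. Up to a positive factor, $K$ is $s$ times the metric on $\Lambda^qp^\perp$ for a $q$-form. For the graviton it is $s(h_{ab}h^{ab}-(h^a{}_a)^2)$ on $\mathrm{Sym}^2p^\perp$. Components with exactly one index along $\nu$ are positive at both ends. The component $h_{\nu\nu}$ and the transverse trace span a hyperbolic plane at both ends. The remaining components are the physical polarizations, and they change sign. For a spinor the eigenvalues are proportional to $1$ and $s$. Their overall sign is fixed by supersymmetry, since $Q(\lambda_+)$ identifies the bosonic and fermionic signatures.

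**Proof of Theorem A.** Since $\dim\Sigma'=k>N/2$, the space $\Sigma'$ contains unit vectors $\lambda_\pm\in\Sigma_\pm$. On $\mathcal F_{-1}$, the map $Q(\lambda_+)$ is an isometry from bosons to fermions, while $Q(\lambda_-)$ reverses the sign of the form. So the bosonic signature of $\mathcal F_{-1}$ is zero. By the bosonic half of (3), that of $\mathcal F_1$ is $2n$.

At $s=1$, an orthonormal basis of $\Sigma'$ and the fermion parity generate a finite group of isometries. Choose a decomposition of $\mathcal F_1$ into positive and negative definite subspaces invariant under this group. Each is a graded module over the Clifford algebra on $k$ generators. Its bosonic part therefore has dimension divisible by $2^{\lceil k/2\rceil-1}$. In the homogeneous case we can work over $\mathbb R$, where the dimension is divisible by $\rho_k$. ∎

**Consequences.** An interacting formulation, expanded about a supersymmetric translation-invariant vacuum, has a quadratic part satisfying (2). So Theorem A applies to it.

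- Maximal supergravity has $N=32$ and $n=128$. Thus $k\le18$, and $k\le17$ in the homogeneous case.
- One maximal vector multiplet, or one $(2,0)$ tensor multiplet, has $N=16$ and $n=8$. Thus $k\le10$, and $k\le9$ in the homogeneous case.
- The same bounds hold for every compact non-abelian gauge group acting linearly on the fields and commuting with supersymmetry. To see this, apply the theorem to the multiplicity space of the adjoint representation of one simple factor. Berkovits's nine is therefore optimal among all homogeneous formulations.
- For $\mathcal N=4$ supergravity with $m$ vector multiplets, $n=16+8m$. Full closure requires $m\equiv6\pmod 8$. The reduction of [11] has $m=6$.

**Lemma 1.** Suppose all supercharges close off shell. If an element $\gamma$ of the compact group has both $1$ and $-1$ as eigenvalues on $\Sigma_-$, then $\operatorname{tr}_\Pi\gamma=0$.

*Proof.* A unit eigenvector for $-1$ gives an isometry of $\mathcal F_1$ that anticommutes with $\gamma$, so $\sigma_1(\gamma)=0$. A unit eigenvector for $1$ gives a sign-reversing automorphism of $\mathcal F_{-1}$ that commutes with $\gamma$, so $\sigma_{-1}(\gamma)=0$. Apply (3). ∎

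## 3. Free theories as matrix factorizations

The definitions below make sense for any bracket, including its restriction to a subspace of $\Sigma$.

Put $P=\mathbb R[p]$, $R=\mathbb R[\lambda]$, $S=P\otimes R$ and $\mathfrak m=(p,\lambda)$. Give $p$ the bidegree $(g,w)=(0,2)$ and $\lambda$ the bidegree $(1,-1)$. Put $t=g+w$. Let $G$ be a real reductive group preserving $W$.

Modules and morphisms are bigraded and equivariant. By complete reducibility, lifts and homotopies can be chosen equivariant. A *free* module is $E\otimes S$, with $E$ a finite-dimensional bigraded representation. The grading $2g+w$ is positive on $\mathfrak m$. Hence summands of free modules are free, and a degree-zero endomorphism that vanishes modulo $\mathfrak m$ is nilpotent.

### Multiplets

A **multiplet** is a free module $M$ with an endomorphism $D$ of bidegree $(1,0)$ such that $D^2=W$. Write $D=\sum D_j$, with $D_j$ of degree $j$ in $\lambda$. Then $D_0$ is a differential, $D_1$ gives the supersymmetries, and the higher terms record their failure to close. The multiplet is **strict** if $D=D_0+D_1$.

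The module $\operatorname{Hom}_S(L,M)$ is a complex under $f\mapsto Df-(-1)^{t(f)}fD$. Morphisms are its invariant cocycles of bidegree zero, and a morphism is null-homotopic if it is a coboundary. A morphism is strict if it does not depend on $\lambda$. A submultiplet is a $D$-stable direct summand of the underlying module.

The shift $M[1]$ lowers $g$ by one and negates $D$. Cones are defined as for complexes. The dual $M^*$ carries $D^T$, and $M^\vee=M^*[-1]$ carries $-D^T$. Call $M$ *minimal* if $D\equiv0\pmod{\mathfrak m}$.

**Lemma 2.** An exact sequence of multiplets with a contractible end term splits. Every multiplet is the sum of a minimal and a contractible one. A morphism is a homotopy equivalence if and only if it is a quasi-isomorphism modulo $\mathfrak m$.

*Proof.* Suppose $1=Dh+hD$ on the quotient, and let $q$ be a module section. Then $Dqh+qhD$ is a section that commutes with $D$. The other case is dual.

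Let $X\subset E$ be a complement to the kernel of $D\bmod\mathfrak m$. Then $XS\oplus D(XS)$ is a contractible submultiplet with minimal quotient. The last assertion reduces to minimal multiplets, where it is Nakayama's lemma. ∎

The complex $\bar M=M/pM$ of free $R$-modules is graded by $t$. Write $H^t(M)$ for its cohomology. Differentiating $D^2=W$ with respect to $p$ shows that $H^t(M)$ is killed by the ideal $I=(\partial W/\partial p_\mu)$. It therefore defines a sheaf $\mathcal H^t(M)$ on the real scheme $Y=\operatorname{Proj}R/I$. These are the pure spinor sheaves of [1, 12].

### Theories

A **theory** is a multiplet $C$ with an antisymmetric isomorphism $\omega:C\to C^\vee$. Equivalently, $\omega$ is a symplectic form of bidegree $(-1,0)$ and $\omega D$ is symmetric. The theory is **off shell** if $D$ is strict and $\omega$ is constant.

Two theories are **equivalent** if there is a homotopy equivalence $f$ with $f^T\omega'f$ homotopic to $\omega$. A theory is **solvable** if it is equivalent to an off-shell one.

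This is the BV formalism with constant supersymmetry ghosts, as used in [17], with the signs absorbed into $\omega$. To see this, write the master action as $\frac12\int\Phi^iH_{ij}(\partial,\lambda)\Phi^j$, and let $\Omega$ be the antibracket matrix. Let $g_i$ be minus the ghost number of $\Phi^i$. The master equation is $(\Omega H)^2=W$.

The field $\Phi^i$ has parity $t_i$, the entry $H_{ij}$ has order $(t_i+t_j)/2$, and $\Omega$ pairs $t$ with $1-t$. Put $\Theta=\operatorname{diag}\big((-1)^{\lfloor t_i/2\rfloor}\big)$. The graded symmetry $H_{ij}(\partial)=(-1)^{t_it_j}H_{ji}(-\partial)$ says exactly that $\Theta H$ is symmetric. Writing $p$ for $\partial$, we take $D=\Omega H$ and $\omega=\Theta\Omega^{-1}$. This dictionary is reversible. The classical action corresponds to $\omega D_0$ on the generators with $g=0$.

**Lemma 3.** Every theory is an orthogonal sum $C_{\min}\perp T$, with $C_{\min}$ minimal and $T$ contractible. Two theories are equivalent if and only if their minimal parts are isometric.

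*Proof.* The restriction of $\omega$ to a minimal summand is a homotopy equivalence between minimal multiplets, so it is an isomorphism. Take the orthogonal complement.

An equivalence $f$ of minimal theories is an isomorphism with $f^T\omega'f=\omega(1+x)$. Here $x$ is a self-adjoint morphism that vanishes modulo $\mathfrak m$, so it is nilpotent. Then $f(1+x)^{-1/2}$ is an isometry. ∎

For contractible $T$, the complex $T/\lambda T$ is split exact. Its classical action is thus a unimodular form plus a zero form, and the same square root makes it constant.

The standard theories are minimal. So **if a standard theory is solvable, its off-shell action is, after an invertible local field redefinition, the original action plus a derivative-free quadratic form in finitely many new fields.** Null directions of that form are pure gauge and can be set to zero.

The next lemma shows that the usual on-shell transformation rules define theories.

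**Lemma 4.** Let $(C_0,D_0)$ be the BV complex over $P$ of a homogeneous action, in degrees $-a\le g\le a+1$, where $d\ge2a+2$. Suppose its cohomology vanishes for $g\le0$ and is finite-dimensional for $g\ge2$. Then supersymmetries that close up to gauge transformations and field equations extend to a theory.

*Proof.* For modules of finite length, $\operatorname{Ext}_P^i(-,P)$ vanishes when $i<d$. So there are no nonzero derived maps $H^g[-g]\to C_0[i]$ for $g\ge2$ and $i\le0$. It follows that a chain endomorphism of negative degree is null-homotopic. So is one of degree zero that vanishes on $H^1$.

Lift the supersymmetries from $g=0$ to the resolution in degrees $g\le0$. Extend them by skew-adjointness to an operator $D_1$ that anticommutes with $D_0$. For $j\ge2$ we must solve
$$D_0D_j+D_jD_0=\delta_{j2}W-\sum_{0<i<j}D_iD_{j-i}.$$
Inductively, the right side is self-adjoint and commutes with $D_0$. Its coefficients in $\lambda$ have degree $2-j$. For $j=2$ it vanishes on $H^1$, by on-shell closure. So a solution exists, and its skew-adjoint part is again a solution. For large $j$, $D_j=0$ by degree. ∎

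This covers hypermultiplets ($a=0$), the ten-dimensional vector multiplet ($a=1$) and linearized eleven-dimensional supergravity ($a=3$). In each case the symbol complex is exact when $p^2\ne0$. At every complex $p\ne0$ it is exact in degrees $g<0$, and dually in degrees $g\ge2$. The hypotheses then follow from the Buchsbaum–Eisenbud exactness criterion [18, Theorem 20.9].

## 4. Off-shell formulations are Lagrangians

We use the following observation twice.

**Lemma 5.** Let $x_1,\dots,x_r$ be a regular sequence on a graded module $Z$. Suppose a differential on $\bigoplus_j\operatorname{Hom}(\Lambda^j\mathbb R^r,Z)$ is the Koszul differential, up to signs on homogeneous elements, plus terms that do not lower $j$. If the projection to $Z/(x)Z$ is a chain map, its kernel is acyclic.

*Proof.* The lowest component of a cocycle in the kernel is a Koszul boundary. Subtracting a coboundary therefore raises the lowest value of $j$. Repeat. ∎

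**Lemma 6.** For every multiplet $M$ and all large $\ell$, there are a strict multiplet $A_\ell$ and a homotopy equivalence $\pi:A_\ell\to M$. If $L$ is strict and its generators have $g<\ell$, then every morphism $f:L\to M$ equals $\pi\hat f$ for a strict morphism $\hat f$.

*Proof.* We truncate the pure spinor superfield complex. Let $U$ be the Clifford algebra over $P$ with generators $Q_\alpha$ of weight one and relation $(\lambda^\alpha Q_\alpha)^2=W$. On $A=\operatorname{Hom}_P(U,M)$ put
$$(Q_\alpha\varphi)(u)=\varphi(uQ_\alpha),\qquad (D_0\varphi)(u)=(-1)^{w(u)}\big(D\varphi(u)-\lambda^\alpha\varphi(Q_\alpha u)\big).$$
Then $D_0^2=W-W=0$, and $D_0$ anticommutes with each $Q_\alpha$. Each $g$-component $A^g$ is finite free over $P$. Since $U\cong P\otimes\Lambda\Sigma$, Lemma 5 shows that $\varphi\mapsto\varphi(1)$ is a quasi-isomorphism $A\to M/\lambda M$.

For large $\ell$, the complex $A^\ell\to A^{\ell+1}\to\cdots$ is therefore exact after its first term. The kernel of its first map is an arbitrarily high syzygy, so it is free over $P$. Replace $A^\ell$ by this kernel and discard the higher terms. Tensor with $R$ and use $D=D_0+\lambda^\alpha Q_\alpha$. This defines $A_\ell$.

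The map $\pi(\varphi\otimes r)=r\varphi(1)$ commutes with $D$. It is a quasi-isomorphism modulo $\lambda$, hence modulo $\mathfrak m$, so it is a homotopy equivalence. Finally, $U$ acts on the $\lambda$-independent elements $x$ of $L$, and we set $\hat f(x)(u)=f(ux)$. ∎

A submultiplet $J$ of a theory is *isotropic* if $J\subset J^\perp$, and *Lagrangian* if $J=J^\perp$.

**Proposition 7.** A theory is solvable if and only if it is equivalent to one with a Lagrangian submultiplet.

*Proof.* In an off-shell theory, the generators with $g\ge1$ span a Lagrangian submultiplet.

Conversely, choose an isotropic module complement $L$ to a Lagrangian. The theory becomes
$$C(L,\beta)=L\oplus L^\vee,\qquad D=\begin{pmatrix}D_L&0\\ \beta&-D_L^T\end{pmatrix},$$
with the standard symplectic form. Here $\beta:L\to L^*$ is a symmetric morphism. It suffices to make both $L$ and $\beta$ strict.

A homotopy $h$ between symmetric morphisms can be symmetrized. Conjugation by $\left(\begin{smallmatrix}1&0\\h&1\end{smallmatrix}\right)$ then shows that homotopic forms $\beta$ give isometric theories. By Lemma 2, $C(L,\beta)$ is therefore equivalent to its restriction to the minimal part of $L$. Consequently $C(L',q^T\beta q)$ is equivalent to $C(L,\beta)$ for every homotopy equivalence $q:L'\to L$.

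By Lemma 6 we may now assume that $L$ is strict. Apply that lemma to $M=L^*$. It gives strict morphisms $\iota:L^*\to A_\ell$ and $\hat\beta:L\to A_\ell$ with $\pi\iota=1$ and $\pi\hat\beta=\beta$. Thus $\iota$ is a homotopy equivalence, and $\iota\beta$ is homotopic to $\hat\beta$.

Take $q=\iota^T$. The symmetric form $\iota\beta\iota^T$ on the strict multiplet $A_\ell^*$ is homotopic to
$$\tfrac12\big(\hat\beta\iota^T+\iota\hat\beta^T\big),$$
which is strict. ∎

Call a morphism $f:L\to C$ *isotropic* if $f^T\omega f$ is null-homotopic. Then $f^T\omega f=D_L^Th-hD_L$, and we may take $h$ symmetric. Define $C_f=L[1]\oplus C\oplus L^\vee[-1]$, with
$$D_f=\begin{pmatrix}-D_L&0&0\\ f&D&0\\ h&-f^T\omega&D_L^T\end{pmatrix},\qquad \omega_f=\begin{pmatrix}0&0&1\\0&\omega&0\\-1&0&0\end{pmatrix}.$$
Multiplying out gives $D_f^2=W$ and shows that $\omega_fD_f$ is symmetric. So $C_f$ is a theory.

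For an isotropic submultiplet $J$, call the theory $J^\perp/J$ a *reduction*. The theory $C$ is the reduction of $C_f$ along its last summand.

**Proposition 8.** A theory $C$ is solvable if and only if its reduction $J^\perp/J$ is.

*Proof.* Suppose the reduction is solvable. By Lemma 3 and Proposition 7,
$$(J^\perp/J)\perp T\cong C'\perp T',$$
where $T,T'$ are contractible and $C'$ has a Lagrangian. By Lemma 2, $T'$ lifts to a submultiplet of $J^\perp\oplus T\subset C\perp T$, and the lift is nondegenerate. Its orthogonal complement is equivalent to $C$, contains $J$, and reduces to $C'$. The preimage of the Lagrangian of $C'$ is a Lagrangian in this complement. So $C$ is solvable.

Conversely, suppose $C$ is solvable. Let $f:J\to C$ be the inclusion, with $h=0$. By the first part, $C_f$ is solvable. The submultiplet $J'=J[1]\oplus J$ of $C_f$ is isotropic and contractible, and its reduction is $J^\perp/J$. By Lemma 2 this reduction lifts to an orthogonal summand of $C_f$. The complement is an extension of $J'^\vee$ by $J'$, so it is contractible. Hence $J^\perp/J$ is equivalent to $C_f$. ∎

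Let **cobordism** be the relation generated by equivalence and reduction. Cobordism classes form an abelian group under $\perp$. The inverse of $(C,\omega)$ is $(C,-\omega)$, because the diagonal is Lagrangian in their sum. Propositions 7 and 8 give
$$C\text{ is solvable}\iff[C]=0. \tag{4}$$

## 5. A vanishing theorem

Suppose all data respect an integer grading $b$ in which $W$, $D$ and $\omega$ have degree zero. Assume that $b(p_\mu)\ge0$. Assume also that $r\ge1$ of the coordinates $\lambda$, called $\epsilon_1,\dots,\epsilon_r$, have $b=-1$, and that the others have $b=0$.

Call $M$ *torsion* if $\operatorname{Hom}_S(M,M')[\epsilon_i^{-1}]$ is acyclic for all $M'$ and all $i$. Equivalently, a power of each $\epsilon_i$ acts null-homotopically on $M$, disregarding $G$. This property is preserved by duals, cones and homotopy equivalences.

**Proposition 9.** If $r$ is odd, or if $b=w$, then every torsion theory is solvable.

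*Proof.* By the degrees of a multiplet we mean the $b$-degrees of its generators.

*Step 1. If $L$ is torsion and $\min b(M)-\max b(L)+r>0$, then every morphism $L\to M$ is null-homotopic.*

Consider the exact Čech complex
$$0\to S\to\bigoplus_iS[\epsilon_i^{-1}]\to\cdots\to S[(\epsilon_1\cdots\epsilon_r)^{-1}]\to Z\to0.$$
The module $Z$ is spanned by monomials in which every $\epsilon_i$ has negative exponent. So it lies in degrees $b\ge r$. Tensor with $\operatorname{Hom}_S(L,M)$ and take the part with $b=0$. The last term vanishes and the localized terms are acyclic. Hence the first term is acyclic.

In particular, a torsion multiplet whose degrees span an interval of length less than $r$ is contractible.

*Step 2. A morphism onto the lowest degree.*

Let $C=E\otimes S$ be a nonzero minimal torsion theory. By duality its extreme degrees are $\pm a$, and $2a\ge r$ by Step 1.

Let $S_0$ be the ring generated by the variables with $b=0$. Write $W=W_0+\sum\epsilon_iw_i$ equivariantly, with $W_0\in S_0$. The part of $C/\epsilon C$ of degree $-a$ is $E_{-a}\otimes S_0$. On it, $D$ induces an operator $D'$ with $D'^2=W_0$. Put
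$$L=E_{-a}\otimes\Lambda[\theta_1,\dots,\theta_r]\otimes S,\qquad D_L=D'(-1)^{\deg\theta}+\sum_i\big(\epsilon_i\theta_i+w_i\partial_{\theta_i}\big),$$
where $\theta_i$ has $(g,w,b)=(0,1,1)$. Then $D_L^2=W$, and the degrees of $L$ lie in $[-a,r-a]$. The operator $\partial_{\theta_i}$ is a null-homotopy of $\epsilon_i$, so $L$ is torsion.

By Lemma 5, the surjection
$$\operatorname{Hom}_S(L,C)\to\operatorname{Hom}_{S_0}(E_{-a}\otimes S_0,\;C/\epsilon C)$$
has acyclic kernel. So the inclusion lifts to a morphism $f:L\to C$. Modulo $\mathfrak m$, it is an isomorphism in degree $-a$.

*Step 3. The case $2a>r$.*

The degrees of $L^\vee$ lie in $[a-r,a]$, so $f$ is isotropic by Step 1. The theory $C_f$ is torsion and cobordant to $C$. Modulo $\mathfrak m$, its part of degree $-a$ is the cone of an isomorphism. By duality, its minimal part has all degrees strictly between $-a$ and $a$.

Repeating this, we reach either zero or the case $2a=r$. If $r$ is odd, we are done.

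*Step 4. The case $2a=r$ and $b=w$.*

The minimal part of the cone of $f$ has degrees in $[1-a,a]$, so it vanishes by Step 1. Here $S_0=\mathbb R$, and $D'=0$ by minimality. Thus $L$ is minimal and $f$ is an isomorphism.

The generators of $L$ with $g\le0$ span a submultiplet, because $D_L$ acts only on the factor $\Lambda[\theta]\otimes S$. This submultiplet is isotropic, because $\omega$ has $g$-degree $-1$ and $S$ has no negative $g$-degrees. It has half the total rank, because $\omega\bmod\mathfrak m$ pairs $g$ with $1-g$. So it is Lagrangian. ∎

**Proof of Theorem B(a).** By (4), it remains to show that $C$ is solvable when all $\mathcal H^t(C)$ vanish. In that case $\bar C[(\lambda^\alpha)^{-1}]$ is split exact for every $\alpha$. Filter $\operatorname{Hom}_S(C,M)[(\lambda^\alpha)^{-1}]$ by powers of $p$. The filtration is finite in each $t$-degree and has acyclic quotients. So $C$ is torsion for $b=w$, and Proposition 9 applies. ∎

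**Proof of Theorem C.** Restrict the theory to $\Sigma_+\oplus\mathbb R\eta$, where $\eta\in\Sigma_-$ is a unit vector with coordinate $\epsilon$. In light-cone coordinates,
$$W=p_+|\lambda_+|^2+\epsilon\sum_ip_i\,l_i(\lambda_+)+p_-\epsilon^2,$$
with the $l_i$ linear.

Let $j$ be the boost weight, with its sign chosen so that $b=w/2-j$ vanishes on $\lambda_+$. The relation between spin and statistics makes $b$ integral. The variables $\epsilon,p_+,p_i,p_-$ have degrees $-1,0,1,2$.

Differentiating $D^2=W$ with respect to $p_-$ shows that $\epsilon^2$ acts null-homotopically. So the theory is torsion, and Proposition 9 applies with $r=1$.

For eleven-dimensional supergravity this gives 17 supercharges. Theorem A excludes more, since $\rho_{18}=512$ does not divide $256$. ∎

## 6. The criterion on the nilpotence variety

**Lemma 10.**

(a) Every finitely generated graded equivariant $R/I$-module, placed in any one $t$-degree, is the cohomology of a multiplet.

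(b) Suppose $H^t(L)=0$ for $t>\tau$ and $H^t(M)=0$ for $t<\tau$. Then homotopy classes of morphisms $L\to M$ correspond bijectively to module morphisms $H^\tau(L)\to H^\tau(M)$.

*Proof.* (a) This is the construction of higher homotopies in [14]. Start with a finite free resolution over $R$, and solve $D^2=W$ order by order in $p$. At order one, the coefficients of $W$ are null-homotopic because they kill the module. At order $j>1$, the obstruction is a chain endomorphism of the resolution of degree $2-2j<0$, so it is null-homotopic. The process stops by degree.

(b) The complex $\operatorname{Hom}_R(\bar L,\bar M)$ has no negative cohomology, and its $H^0$ is $\operatorname{Hom}_R(H^\tau L,H^\tau M)$. Since $t(p)=2$, filtering by powers of $p$ shows that $(p)\operatorname{Hom}_S(L,M)$ has no cohomology below degree 2. So reduction modulo $p$ is an isomorphism on $H^0$. ∎

**Proof of Theorem B(b).** By transitivity, every equivariant coherent sheaf on $Y$ is a vector bundle. Its sheaves $\mathcal Ext^i(-,\mathcal O)$ on the ambient projective space vanish for $i\ne c$. Hence
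$$\mathcal H^t(M^\vee)\cong\mathcal H^{c+1-t}(M)^*\otimes\mathcal K, \tag{5}$$
naturally in $M$, for a fixed line bundle $\mathcal K$.

Put $\tau=(c+1)/2$. Then $\omega$ gives a perfect $\mathcal K$-valued pairing on $\mathcal E=\mathcal H^\tau(C)$, which depends only on the equivalence class of $C$. This is the pairing meant in the theorem.

*Necessity.* By Proposition 7 we may assume that $C$ has a Lagrangian $J$. Then $C/J=J^\vee$, and
$$\mathcal H^\tau(J)\to\mathcal E\to\mathcal H^\tau(J)^*\otimes\mathcal K$$
is exact. So the image of the first map equals its own orthogonal complement.

*Sufficiency.* Let $\mathcal L\subset\mathcal E$ be Lagrangian, and let $\Gamma\subset H^\tau(C)$ be the submodule of elements whose sections lie in $\mathcal L$.

Using Lemma 10, take cones to kill the modules $H^t(C)$ for $t<\tau$, starting from the lowest. Then kill $\Gamma$ in the same way. This gives a morphism $C\to M$. Its cone, shifted by $[-1]$, is a multiplet $L$ with a morphism $f:L\to C$. The map $f$ identifies $H^t(L)$ with $H^t(C)$ for $t<\tau$ and with $\Gamma$ for $t=\tau$, and $H^t(L)=0$ for $t>\tau$.

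Choose a regular sequence $x_1,\dots,x_c$ in $I$. For $R/I$-modules, $\operatorname{Ext}^i_R(-,R)$ vanishes when $i<c$. So $H^t(L^\vee)=0$ for $t<\tau$. Up to a shift of grading,
$$H^\tau(L^\vee)\cong\operatorname{Ext}^c_R(\Gamma,R)\cong\operatorname{Hom}_R(\Gamma,R/(x)).$$
This module has no nonzero submodule of finite length, because $c<N$.

The map $\Gamma\to H^\tau(L^\vee)$ induced by $f^T\omega f$ vanishes on $Y$, since $\mathcal L$ is isotropic. It is therefore zero. By Lemma 10(b), $f$ is isotropic.

By (5), the sequence
$$0\to\mathcal H^t(L)\to\mathcal H^t(C)\to\mathcal H^t(L^\vee)\to0$$
is exact for every $t$. The three-step filtration of $C_f$ now shows that all its sheaves vanish. By part (a), $C$ is solvable. ∎

## 7. Vector multiplets and hypermultiplets

If $X$ is a real representation with a nondegenerate invariant symmetric form, then $X\otimes C$ is a theory. Its class is additive in $X$, and it changes sign when the form does.

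### Proof of Theorem D

*Existence.* Let $C$ be the ten-dimensional vector multiplet, with $G=\mathrm{Spin}(9,1)$. Here $Y$ is the variety of pure spinors, which is smooth and homogeneous of codimension 5.

For a pure spinor $Q$, the subspace $[Q,\Sigma_{\mathbb C}]\subset V_{\mathbb C}$ is maximal isotropic. These subspaces form an equivariant Lagrangian subbundle $\mathcal T\subset V\otimes\mathcal O_Y$. It is defined over $\mathbb R$ because the bracket is.

The subbundle $\Lambda^2\mathcal T\wedge V\subset\Lambda^3V\otimes\mathcal O_Y$ has rank $10+50=60$, which is half of 120. It is isotropic, because a $3\times3$ Gram matrix with a zero $2\times2$ block is singular. So it too is Lagrangian.

Tensor these two subbundles with $\mathcal H^3(C)$. Theorem B gives
$$[V\otimes C]=0,\qquad[\Lambda^3V\otimes C]=0. \tag{6}$$
These relations persist when we restrict the group. They also persist under dimensional reduction, which sets some of the $p_\mu$ to zero.

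Forget the group. Since $V$ has signature $(9,1)$, the first relation becomes $8[C]=0$. By (4), this proves existence in (a).

Now reduce to $d=4$, with $G=\mathrm{Spin}(3,1)$, so that $V=V_4\oplus\mathbb R^6$. In Lorentzian signature the Hodge star reverses the sign of the metric. Hence $[\Lambda^3V_4\otimes C]=-[V_4\otimes C]$ and $2[\Lambda^2V_4\otimes C]=0$. Using
$$\Lambda^3V=\mathbb R^{20}\oplus15\,V_4\oplus6\,\Lambda^2V_4\oplus\Lambda^3V_4,$$
the relations (6) become
$$[V_4\otimes C]=-6[C],\qquad20[C]+14[V_4\otimes C]=0.$$
So $64[C]=0$. This proves existence in (b).

*Necessity in (a).* Theorem A gives $128\mid16m$.

*Necessity in (b).* Apply (3) to the rotations about $e_1$. Let $z$ be the character of helicity $\frac12$, and put $u=z+z^{-1}$. Then $\operatorname{ch}\Pi=m(u+2)^2$.

At $s=\pm1$, the space $\Sigma$ is an orthogonal sum of eight rotation planes, on which $W$ has signs $\varepsilon_i$. By (1), all eight signs are positive at $s=1$, and four are negative at $s=-1$.

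Each plane gives a creation operator of character $z$, which multiplies the form on vacuum vectors by $\varepsilon_i$. The Fock decomposition of $\mathcal F_s$ therefore shows that $\sigma_s$ is divisible by $\prod_i(1+\varepsilon_iz)$ in $\mathbb Z[z^{\pm1}]$. The formulation is homogeneous, so $\mathcal F_s$ has a real form and $\sigma_s\in\mathbb Z[u]$. Thus
$$\sigma_1=\alpha_+\,(u+2)^4,\qquad\sigma_{-1}=\alpha_-\,(u^2-4)^2,\qquad\alpha_\pm\in\mathbb Z[u].$$

The stabilizer of $p(-1)$ is $SL_2(\mathbb R)$. Its irreducible real representations of half-integer spin are symplectic. Their multiplicity spaces in the real quadratic space $\mathcal F_{-1}$ are therefore symplectic too, and so contribute zero to $\sigma_{-1}$. Hence $\alpha_-\in\mathbb Z[u^2]$.

Put $v=u+2$ and work modulo $v^2$. Since $u^2\equiv4-4v$, we have $\alpha_-\equiv x+4yv$ for integers $x,y$. Dividing (3) by $v^2$ and then reducing gives
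$$2m\equiv-(x+4yv)(16-8v)\equiv-16x+(8x-64y)v .$$
So $x=8y$ and $m=-64y$.

*Part (c).* As a representation of the transverse $\mathrm{Spin}(8)$, we have $\Pi=m(V_\perp\oplus\Sigma_-)$. Choose $\gamma$ acting on $\Sigma_-$ as $\operatorname{diag}(-1,-1,1,1,1,1,1,1)$. By triality, $\gamma$ has eigenvalues $\pm i$ and trace zero on $V_\perp$. So $\operatorname{tr}_\Pi\gamma=4m\ne0$, which contradicts Lemma 1.

We can choose $\gamma$ in a maximal torus coming from $\mathrm{Spin}(2)\times\mathrm{Spin}(6)$. The same argument therefore applies in four dimensions. ∎

### Proof of Theorem E

*Necessity.* The transverse group is $SU(2)_+\times SU(2)_-$. After complexification,
$$\Sigma_\pm=\mathbf 2_\pm\otimes\mathbf 2_R,\qquad\Pi=(\mathbf 2_R\oplus\mathbf 2_+)\otimes F.$$
Let $\mathbf i=\operatorname{diag}(i,-i)$, and take
$$\gamma=(1,\mathbf i,\mathbf i,h)\in SU(2)_+\times SU(2)_-\times SU(2)_R\times G_f.$$
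It has both eigenvalues $\pm1$ on $\Sigma_-$. By Lemma 1,
$$0=\operatorname{tr}_F(\mathbf i,h)=\sum_{j\in\mathbb Z}(-1)^j\operatorname{tr}_{F_j}h$$
for every $h\in G_f$. This is the stated condition.

*Sufficiency.* Write $C_F$ for the theory. Here $Y_{\mathbb C}=\mathbb P^1\times\mathbb P^3$ has codimension 3. The sheaf $\mathcal H^2(C_F)$ is the cokernel of the supersymmetry map from spinors to scalars. Over $\mathbb C$ it is $\mathcal O(1,0)\otimes F$, up to a twist [1, §3.2].

For $F=\mathbf 2$ this bundle has exactly one equivariant line subbundle, since a Borel subgroup of $SL_2$ fixes exactly one line. It is the subbundle in the Euler sequence studied in [1, §5.3]:
$$0\to\mathcal O\to\mathcal O(1,0)\otimes\mathbf 2\to\mathcal O(2,0)\to0.$$
By uniqueness, it equals both its complex conjugate and its orthogonal complement. So $[C_{\mathbf 2}]=0$ by Theorem B. It follows that $[C_{X\otimes\mathbf 2}]=0$ for every real representation $X$.

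Suppose $V_j\otimes F'$ is quaternionic and $j>0$. Then $X=V_{j-1/2}\otimes F'$ is real, and
$$X\otimes\mathbf 2=(V_j\oplus V_{j-1})\otimes F',\qquad V_{-1/2}=0 .$$
By induction on $j$, half-integer isospins contribute nothing to $[C_F]$, and
$$[C_F]=\sum_{j\in\mathbb Z}(-1)^j[C_{F_j}].$$
This vanishes under the stated condition, so $C_F$ is solvable by (4). ∎
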